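# Polynomial Diffeomorphisms of $\mathbf C^2$: Unstable Slices and the Rigidity of Julia Sets

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

We consider polynomial diffeomorphisms $f$ of $\mathbf C^2$ and ask how much of $f$ can be recovered from its Julia set. The maps called $f$ and $g$ will always have dynamical degree at least two. Let $K^\pm$ be the set of points whose forward/backward orbits are bounded, and put $J^\pm=\partial K^\pm$, $K=K^+\cap K^-$ and $J=J^+\cap J^-$. Let $\mu$ be the measure of maximal entropy and $J^*\subset J$ its support. None of $K$, $J$, $J^*$, $\mu$ changes when $f$ is replaced by a nonzero iterate. The problem is whether this is the only ambiguity.

For polynomials of one variable there is a well known route. The Julia set determines its Green function, which determines the Böttcher coordinate, and this leads to a functional equation (see [Be]). The route is not available for rational maps. There the problem is understood for the measure of maximal entropy [LP], but not in general for the Julia set.

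In $\mathbf C^2$, Lamy [La] proved that the unbounded set $J^+$ determines $f$ up to iteration. The compact set $J$ is harder to exploit. If $f$ and $g$ are compositions of Hénon maps *in the same coordinates*, then $J_f=J_g$ implies that they have a common iterate ([La], [DF]). The reason is that the rate of escape is then the pluricomplex Green function of $K$. Two maps cannot usually be put in this form simultaneously, and the argument breaks down.

Recently Dujardin [D] deduced from measure rigidity theorems in random dynamics that $\mu_f=\mu_g$ implies a common iterate, provided that one of the maps is not volume preserving or has disconnected Julia set. He conjectures that the proviso is unnecessary, and he poses the problem for $J_f=J_g$, which he describes as widely open. Our main result (Theorem 5.2) settles both questions.

**Theorem.** *Let $f$ and $g$ be polynomial diffeomorphisms of dynamical degree at least two, and let $h$ be a biholomorphism of $\mathbf C^2$. The following are equivalent:*

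1. *$h$ is polynomial, and $hf^nh^{-1}=g^m$ for some nonzero integers $n,m$.*
2. *$h(J_f)=J_g$.*
3. *$h(J^*_f)=J^*_g$.*
4. *$h(K_f)=K_g$.*
5. *$h_*\mu_f=\mu_g$.*
6. *$h_*\mu_f$ and $\mu_g$ are not mutually singular.*

The questions of [D] concern the case $h=\mathrm{id}$. Allowing transcendental $h$ extends the theorem of Cantat and Dujardin [CD1] that holomorphically conjugate maps are polynomially conjugate, since no conjugacy is assumed. For biholomorphisms which preserve $K^+$, see [BV].

We study Green functions on unstable manifolds, as do Bedford and Smillie [BS5], whose formula (0.1) below we use in §6. They let an unstable manifold $W^u(p)\cong\mathbf C$ play the part of the dynamical plane of a polynomial. The forward rate of escape $G^+$, restricted to $W^u(p)$, is treated as a planar Green function. It is studied through the way $W^u(p)$ crosses the level sets of the Böttcher function $\varphi^+$, and its critical points are the points of tangency. These carry a measure $\mu_c^-$, and the positive Lyapunov exponent of $\mu$ is

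$$\lambda^+=\log d+\int_{\{1\le G^+<d\}}G^+\,\mu^-_c. \tag{0.1}$$

Our starting point is that these planar Green functions can be seen in $\mu$ without knowing the map. If we magnify $\mu$ at a typical point, along suitable scales, we obtain the product of the Laplacians of two of them, one unstable and one stable. We call these factors slices. If $\mu_f$ and $\mu_g$ are not mutually singular, then a single measure is a product in two ways. Either the two pairs of axes agree, or the support of some slice is a union of parallel lines. Such a slice has no critical points, and $\varphi^+$ is an exponential function along it. We show that this is impossible. So the axes agree, and from this we recover $J^+$ and $J^-$.

When critical points are present, more is true. By (0.1) the Green function of a slice then has order of growth less than one, and we show that a single slice determines the map. This gives a local result (Theorem 6.1), analogous to those of [DFG] and [JX] in one variable.

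**Theorem.** *Suppose that $f$ is not volume preserving or that $J_f$ is disconnected. Let $h$ be an injective holomorphic map from an open set $U\subset\mathbf C^2$ into $\mathbf C^2$. If $h_*(\mu_f|_U)$ and $\mu_g$ are not mutually singular, then some nonzero iterates of $f$ and $g$ are conjugate by a polynomial diffeomorphism.*

The use of magnifications to prove that two invariant measures are mutually singular is familiar from fractal geometry; see Hochman [Ho]. Other borrowed arguments are credited where they occur. We make no use of random dynamics.

In §1 we collect known results and prove two lemmas on Green functions. In §2 we obtain slices as limits of magnifications, and in §3 we show that no slice is flat. In §4 we recover the stable and unstable directions from the measure class of $\mu$. The main theorem is proved in §5 and the local theorem in §6.

## §1. Green Functions

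By [FM], $f$ is polynomially conjugate to a map in *standard form*

$$f=f_1\circ\cdots\circ f_m,\qquad f_j(x,y)=(y,\,p_j(y)-a_jx),$$

where $p_j$ is monic of degree $d_j\ge2$ and $a_j\ne0$. The dynamical degree is $d=d_1\cdots d_m$. The following facts about maps in standard form are in [BS1], [BS3] and [HO].

The functions $G^\pm=\lim d^{-n}\log^+\|f^{\pm n}\|$ are continuous and plurisubharmonic, and $G^\pm\circ f^{\pm1}=dG^\pm$. They vanish exactly on $K^\pm$ and are pluriharmonic on $U^\pm=\mathbf C^2-K^\pm$. Further,

$$G:=\max(G^+,G^-)=\log^+\|z\|+O(1). \tag{1.1}$$

In particular $G^+$ is a proper function on $K^-$. With $\mu^\pm=\frac1{2\pi}dd^cG^\pm$ we have

$$\mu=\mu^+\wedge\mu^-=\big(\tfrac1{2\pi}dd^cG\big)^2.$$

The set $K$ is polynomially convex and $J^*$ is its Shilov boundary. So $K$ is the holomorphically convex hull in $\mathbf C^2$ of both $J^*$ and $J$.

For $R$ large, $V^+=\{|y|>\max(|x|,R)\}$ is forward invariant and contained in $U^+$. It carries a holomorphic function $\varphi^+$ with

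$$\log|\varphi^+|=G^+,\qquad \varphi^+\circ f=(\varphi^+)^d,\qquad \varphi^+=y+O(1). \tag{1.2}$$

There is an $R_0$ such that

$$K^-\cap\{G^+>R_0\}\subset V^+. \tag{1.3}$$

For a general $f$ we define $G^\pm$ by means of a conjugacy to standard form. They are determined up to positive factors, which will not matter. Replacing $f$ by $f^{-1}$ interchanges $G^+$ and $G^-$.

We will use the following results.

**(A)** ([FS]; see also [DS].) The only positive closed $(1,1)$-current of mass one supported on $K^+$ is $\mu^+$. Applied to an Ahlfors current, this shows that the closure of the image of any nonconstant holomorphic map $\mathbf C\to K^+$ contains $J^+$.

**(B)** ([La, Theorem 5.4].) If $G^+_f$ and $G^+_g$ are proportional, then $f^n=g^m$ for some $n,m\ge1$.

**(C)** ([BS3], [BLS].) The measure $\mu$ is ergodic, and its exponents satisfy $\lambda^-\le-\log d$ and $\lambda^+\ge\log d$. At almost every $p$ there is an Oseledets splitting $E^s(p)\oplus E^u(p)$. The stable manifold $W^s(p)\subset K^+$ is an injectively immersed copy of $\mathbf C$ tangent to $E^s(p)$. Two stable manifolds are equal or disjoint. There are compact sets of measure arbitrarily close to one on which local stable disks of a fixed size depend continuously on the point.

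**(D)** ([BLS, Theorem 4.7].) On Pesin boxes, $\mu$ is the product of transversal measures induced by $\mu^+$ and $\mu^-$. These have no atoms, since $G^\pm$ are continuous. So if $S$ is a Borel set, almost every $p\in S$ is a limit, in the topology of $W^s(p)$, of other points of $S\cap W^s(p)$.

When $h$ is injective and holomorphic, $h^*\mu_g$ denotes the measure $B\mapsto\mu_g(h(B))$. Our first lemma is a form of Levenberg's comparison theorem [Le], whose relevance to the problem is pointed out in [D].

**Lemma 1.1.** *Let $h$ be injective and holomorphic near $K_f$, with $h(K_f)\subset K_g$. Then the restriction of $h^*\mu_g$ to $K_f$ is at most a constant times $\mu_f$.*

**Proof.** Put $u=G_g\circ h$. Choose $\eta>0$ so that $h$ is defined near the compact set $\{G_f\le\eta\}$, and choose $C$ so that $u\le CG_f$ on $\{G_f=\eta\}$. Both functions vanish on $K_f$, and $(dd^cG_f)^2=0$ off $K_f$. By the comparison principle [BT], $u\le CG_f$ on $\{G_f<\eta\}$.

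On this set the functions $u_\epsilon=\max(u+\epsilon,CG_f)$ converge uniformly to $CG_f$ as $\epsilon\to0$. Each equals $u+\epsilon$ near $K_f$, so $(dd^cu_\epsilon)^2\ge(dd^cu)^2|_{K_f}$. In the limit, $C^2(dd^cG_f)^2\ge(dd^cu)^2|_{K_f}$. $\square$

**Lemma 1.2.** *Let $h$ be a biholomorphism of $\mathbf C^2$. Suppose there is a nonconstant holomorphic map $\psi:\mathbf C\to K^+_f$ with $h(\psi(\mathbf C))\subset K^+_g$. Then $G^+_g\circ h=cG^+_f$ for some $c>0$.*

**Proof.** Composing $h$ with polynomial diffeomorphisms, we may assume that $f$ and $g$ are both in standard form. By (A), $u=G^+_g\circ h$ vanishes on $J^+_f$. A vertical line $L$ meets $K^+_f$ in a compact set whose boundary in $L$ lies in $J_f^+$. By the maximum principle, $u$ vanishes on $K^+_f$. The same reasoning applies to $h^{-1}$ and the curve $h\circ\psi$. So $h(K^+_f)=K^+_g$, and $u$ is positive and pluriharmonic on $U^+_f$.

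A positive harmonic function near infinity in $L$ has the form $c\log|y|+O(1)$, where $2\pi c$ is its flux through a large circle. For $u$ this flux does not depend on $L$, since $d^cu$ is closed on $V^+$. On each $L$ the continuous function $u-cG^+_f$ is bounded, vanishes on $L\cap K^+_f\neq\emptyset$, and is harmonic elsewhere. Hence it is zero. $\square$

## §2. Slices as Limits of Magnifications

We need a class of curves somewhat larger than the class of unstable manifolds. An *unstable curve* of $f$ is a nonconstant holomorphic map $\psi:\mathbf C\to K^-$ such that $\log^+\|\psi(t)\|=O(|t|^\theta)$ at infinity for some $\theta$. We then say that $\psi$ has order at most $\theta$. We put

$$A_\psi=G^+\circ\psi,\qquad \nu_\psi=\tfrac1{2\pi}dd^cA_\psi,\qquad E_\psi=\operatorname{supp}\nu_\psi,$$

and we call $\nu_\psi$ the *slice* defined by $\psi$.

By (1.1), $A_\psi$ is unbounded and is $O(|t|^\theta)$. Being nonnegative, it is not harmonic on all of $\mathbf C$, so $E_\psi\neq\emptyset$. It is harmonic where it is positive, and the minimum principle gives

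$$E_\psi=\partial\{A_\psi=0\}=\partial\,\psi^{-1}(K^+). \tag{2.1}$$

Since $A_\psi$ is continuous, $\nu_\psi$ has no atoms, and $E_\psi$ has no isolated points.

**Proposition 2.1.** *Fix $\theta>\log d/\lambda^+$. For $\mu$ almost every $p$ there are a set $\mathcal N\subset\mathbf N$ of lower density greater than $4/5$, and integers $n(k)$, with the following property. Let $\ell$ be a linear form with kernel $E^s(p)$. Every infinite subset of $\mathcal N$ contains a sequence along which*

$$f^{n(k)}(p+e^{-k}z)\longrightarrow\psi(\ell(z))$$

*locally uniformly in $z\in\mathbf C^2$, where $\psi$ is an unstable curve of order at most $\theta$.*

**Proof.** Write $\lambda=\lambda^+$. Choose $\epsilon>0$ with $10\epsilon<\lambda$ and $\log d/(\lambda-3\epsilon)\le\theta$, and put $\kappa=\lambda-2\epsilon$. By the Oseledets Theorem (see [PS]) there is a measurable function $\gamma\ge1$ with $\gamma\circ f^{\pm1}\le e^\epsilon\gamma$ such that, for almost every $q$ and all $j\ge0$,

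$$\|Df^j(q)\|\le\gamma(q)e^{j(\lambda+\epsilon)},\qquad \|Df^j|_{E^u(q)}\|\ge\gamma(q)^{-1}e^{j(\lambda-\epsilon)}. \tag{2.2}$$

Write $f(q+v)=f(q)+Df(q)v+R_q(v)$. Choose $M>1$ so that for $q\in K$ and $\|v\|,\|v'\|\le1$ we have $\|Df(q)\|\le M$ and

$$\|R_q(v)-R_q(v')\|\le M\max(\|v\|,\|v'\|)\,\|v-v'\|. \tag{2.3}$$

*The scales.* Choose $L$ so that $(1+\log M)\,\mu\{\gamma>L\}<\lambda/5$. Take $p$ typical for the theorems of Oseledets and Birkhoff, and put $p_j=f^j(p)$ and $b_j=\|Df^j|_{E^u(p)}\|$. For $k\ge1$ let $n(k)$ be the least $n$ with $b_n\ge e^k$. Then

$$e^k\le b_{n(k)}\le Me^k,\qquad n(k)/k\to1/\lambda.$$

The function $n(k)$ is nondecreasing and takes each value at most $1+\log M$ times. So, by the ergodic theorem, the set $\mathcal N=\{k:\gamma(p_{n(k)})\le L\}$ has lower density greater than $4/5$.

*The linear estimate.* For $k\in\mathcal N$ write $n=n(k)$ and $r=e^{-k}$. Note that $\gamma(p_j)\le Le^{(n-j)\epsilon}$ for $j\le n$. Define a norm on $\mathbf C^2$ by

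$$N_k(v)=\max_{0\le j\le n}e^{(n-j)\kappa}\,r\,\|Df^j(p)v\|.$$

By (2.2),

$$rb_j\le rb_n\,\gamma(p_j)e^{-(n-j)(\lambda-\epsilon)}\le MLe^{-(n-j)\kappa}.$$

So $N_k(v)\le ML\|v\|$ for $v\in E^u(p)$. For $v\in E^s(p)$ the vectors $Df^j(p)v$ are bounded, and $e^{n\kappa-k}\to0$ because $\kappa<\lambda$. Thus there is a $C_0$, independent of $k$, such that

$$N_k(v)\le C_0\|v\|\ \text{ for all }v,\qquad N_k(v)\to0\ \text{ for }v\in E^s(p). \tag{2.4}$$

*The nonlinear estimate.* Put

$$C_1=2C_0+4LMC_0\sum_{l\ge1}e^{-l(\lambda-6\epsilon)}.$$

Given $\rho\ge1$, let $s=s(\rho)$ be the least nonnegative integer with $e^{s(\lambda-3\epsilon)}\ge C_1\rho$. We claim that for $\|z\|,\|z'\|\le\rho$ and $0\le j\le n-s$,

$$\|f^j(p+rz)-f^j(p+rz')\|\le2e^{-(n-j)\kappa}N_k(z-z'). \tag{2.5}$$

This is clear for $j=0$. Assume it for all indices $i<j$ and all $z,z'$ in the ball. Put $v_i=f^i(p+rz)-p_i$, and define $v_i'$ likewise. Comparing $z$ and $z'$ with $0$ gives

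$$\|v_i\|,\|v_i'\|\le2C_0\rho\,e^{-(n-i)\kappa}\le1\qquad(i<j).$$

We have

$$v_j-v_j'=r\,Df^j(p)(z-z')+\sum_{i<j}Df^{j-i-1}(p_{i+1})\big(R_{p_i}(v_i)-R_{p_i}(v_i')\big).$$

The first term has norm at most $e^{-(n-j)\kappa}N_k(z-z')$. By (2.2) and (2.3), the $i$-th term of the sum has norm at most

$$\begin{aligned}&Le^{(n-i)\epsilon}e^{(j-i)(\lambda+\epsilon)}\cdot4MC_0\rho\,e^{-2(n-i)\kappa}N_k(z-z')\\&\qquad=4LMC_0\rho\;e^{-(n-j)(\lambda-3\epsilon)}e^{-(j-i)(\lambda-6\epsilon)}\cdot e^{-(n-j)\kappa}N_k(z-z').\end{aligned}$$

Since $n-j\ge s$, the whole sum is at most $e^{-(n-j)\kappa}N_k(z-z')$. This proves (2.5).

*The limit.* Put $\Psi_k(z)=f^n(p+rz)$. By (2.5), for $k$ large and $\|z\|\le\rho$, the point $f^{n-s}(p+rz)$ lies within distance one of $K$. Since $s$ does not depend on $k$, the maps $\Psi_k$ are uniformly bounded on the ball of radius $\rho$. On that ball they satisfy

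$$G^+\circ\Psi_k\le C\,d^{s(\rho)}\le C'\rho^\theta,$$

with constants independent of $\rho$.

Let $\Psi$ be a locally uniform limit of a subsequence. By (2.4) and (2.5), $\Psi(z)=\Psi(z')$ when $z-z'\in E^s(p)$, so $\Psi=\psi\circ\ell$. The map $\psi$ is nonconstant because $rb_n\ge1$. It takes values in $K^-$ because $G^-\circ\Psi_k=d^{-n}G^-(p+rz)\to0$. Its order is at most $\theta$ by the last display and (1.1). $\square$

**Remark.** By (0.1), we may take $\theta<1$ exactly when the critical measure $\mu^-_c$ is nonzero. This will be used in §6.

## §3. Nonexistence of Flat Slices

Say that an unstable curve is *flat* if $E_\psi$ is a union of vertical lines. The linearizing maps of power maps and Chebyshev polynomials show that the analogous behavior does occur in one variable. Cantat and Dujardin [CD2] have proved that a complex slice of $J^+$ is never a smooth curve. We need a variant of their theorem, which we prove directly.

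**Lemma 3.1.** *Let $f$ be in standard form and let $\psi$ be flat. There are real numbers $a_-\le a_+$, and $c_\pm\ge0$ not both zero, such that*

$$A_\psi(t)=c_+\max(\operatorname{Re}t-a_+,0)+c_-\max(a_--\operatorname{Re}t,0).$$

*In particular $A_\psi$ has no critical points where it is positive. Further,*

$$y\circ\psi(t)=b_+e^{c_+t}+b_-e^{-c_-t}+b_0,$$

*where $b_\pm\ne0$ if $c_\pm\ne0$.*

**Proof.** Each component of $\mathbf C-E_\psi$ is a vertical strip or half plane. On it $A_\psi$ is harmonic and nonnegative, with boundary values zero by (2.1). On a strip $A_\psi$ vanishes, by the Phragmén–Lindelöf principle, because it has polynomial growth. On a half plane it is a nonnegative multiple of the distance to the boundary. This gives the first formula.

Suppose $c_+>0$. By (1.3), $\psi$ maps a half plane $\{\operatorname{Re}t>T\}$ into $V^+$. There $\varphi^+\circ\psi$ has modulus $e^{c_+(\operatorname{Re}t-a_+)}$, so it equals $b_+e^{c_+t}$ with $b_+\ne0$. By (1.2), $y\circ\psi-b_+e^{c_+t}$ is bounded on this half plane. If $c_+=0$, the same holds with $b_+=0$, since $\psi$ is bounded wherever $A_\psi$ is bounded.

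We argue in the same way on a left half plane. On the strip which remains, $A_\psi$ is bounded, and so is $\psi$. Thus $y\circ\psi-b_+e^{c_+t}-b_-e^{-c_-t}$ is a bounded entire function, hence a constant. $\square$

**Proposition 3.2.** *If $\psi$ is an unstable curve, the group of translations of $\mathbf C$ which preserve $E_\psi$ is discrete.*

**Proof.** We may assume that $f$ is in standard form. The group is closed, so if it is not discrete it contains a real line. After rotating the variable $t$ we may assume that $\psi$ is flat and that $c_+>0$.

By Lemma 3.1, $y\circ\psi$ is a finite linear combination of functions $e^{ct}$ with $c$ real. The same is true of $x\circ\psi$. Indeed $f_1^{-1}ff_1$ is in standard form, $f_1^{-1}\circ\psi$ is a flat unstable curve for it by (2.1), and the second coordinate of $f_1^{-1}\circ\psi$ is $x\circ\psi$. Let $\Lambda\subset\mathbf R$ be the group generated by the finitely many exponents which occur in $x\circ\psi$ and $y\circ\psi$.

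For $n\ge0$ the curve $f^{-n}\circ\psi$ is flat, with Green function $d^{-n}A_\psi$. By Lemma 3.1 the exponent $c_+/d^n$ occurs in $y\circ f^{-n}\circ\psi$ with a nonzero coefficient. But this function is a polynomial in $x\circ\psi$ and $y\circ\psi$. Since distinct exponentials are linearly independent, $c_+/d^n\in\Lambda$ for every $n$. This is impossible in a finitely generated free abelian group. $\square$

## §4. Recovering the Stable/Unstable Directions

The next lemma is an elementary analog, for sets, of the Darmois–Skitovich theorem on independent linear forms.

**Lemma 4.1.** *Let $(\ell_1,\ell_2)$ and $(\ell_3,\ell_4)$ be two systems of linear coordinates on $\mathbf C^2$, and let $E_1,\dots,E_4$ be nonempty subsets of $\mathbf C$. Suppose that $E_1$ and $E_2$ have no isolated points, and that the group of translations preserving each of them is discrete. If*

$$X:=\{\ell_1\in E_1,\ \ell_2\in E_2\}=\{\ell_3\in E_3,\ \ell_4\in E_4\},$$

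*then $\{\ker\ell_1,\ker\ell_2\}=\{\ker\ell_3,\ker\ell_4\}$.*

**Proof.** Let $Q$ be the projection onto $\ker\ell_4$ along $\ker\ell_3$, and let $(q_{ij})$ be its matrix in the coordinates $(\ell_1,\ell_2)$. If $z,z'\in X$, then $z+Q(z'-z)$ has the same $\ell_4$-coordinate as $z$ and the same $\ell_3$-coordinate as $z'$. So it belongs to $X$.

Take $z=(u,s)$ and $z'=(u,s')$, with $u\in E_1$ and $s,s'\in E_2$ arbitrary. We find that $u+q_{12}(s'-s)\in E_1$. Since $s$ and $s'$ may be interchanged, translation by $q_{12}(s'-s)$ preserves $E_1$. The difference $s'-s$ can be nonzero and arbitrarily small, so $q_{12}=0$. In the same way $q_{21}=0$. Thus $Q$ is diagonal, and its kernel and image are the coordinate axes. $\square$

Let $h:U\to\mathbf C^2$ be injective and holomorphic on an open set $U$. Write $h^*\mu_g=\rho\,\mu_f+\sigma$ on $U$, where $\sigma$ is singular with respect to $\mu_f$, and put

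$$S=\{p\in U:\rho(p)>0\}.$$

The measures $h_*(\mu_f|_U)$ and $\mu_g$ fail to be mutually singular exactly when $\mu_f(S)>0$. A property which holds $\mu_g$ almost everywhere holds at $h(p)$ for $\mu_f$ almost every $p\in S$.

**Proposition 4.2.** *Fix $\theta>\log d_f/\lambda^+_f$. For $\mu_f$ almost every $p\in S$:*

1. *$Dh(p)$ maps the pair $\{E^s_f(p),E^u_f(p)\}$ onto the pair $\{E^s_g(h(p)),E^u_g(h(p))\}$.*
2. *If it maps $E^s_f(p)$ to $E^s_g(h(p))$, then there are an unstable curve $\psi$ of $f$, of order at most $\theta$, and an unstable curve $\tilde\psi$ of $g$, whose slices are proportional.*

**Proof.** By the Besicovitch differentiation theorem, almost every $p\in S$ satisfies

$$|h^*\mu_g-\rho(p)\mu_f|\big(B(p,r)\big)=o\big(\mu_f(B(p,r))\big)\qquad(r\to0). \tag{4.1}$$

Apply Proposition 2.1 to $f$ and $f^{-1}$ at $p$, and to $g$ and $g^{-1}$ at $h(p)$. The four sets $\mathcal N$ have lower density greater than $4/5$, so their intersection is infinite. We choose a sequence of $k$ in it along which all four limits exist. Let $n_1,\dots,n_4$ be the corresponding times, which depend on $k$. Let $\psi_1,\dots,\psi_4$ be the limit curves and $\nu_1,\dots,\nu_4$ their slices.

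Put $T_k(z)=p+e^{-k}z$. Then, locally uniformly,

$$d_f^{n_1}\,G^+_f\circ T_k\to A_{\psi_1}\circ\ell_1,\qquad d_f^{n_2}\,G^-_f\circ T_k\to A_{\psi_2}\circ\ell_2,$$

where $\ker\ell_1=E^s_f(p)$ and $\ker\ell_2=E^u_f(p)$. The wedge product is continuous under locally uniform convergence of the potentials [BT]. Hence

$$d_f^{n_1+n_2}\,T_k^*\mu_f\to m:=(\ell_1,\ell_2)^*(\nu_1\otimes\nu_2).$$

Since $h(T_k(z))=h(p)+e^{-k}(Dh(p)z+o(1))$, we obtain in the same way

$$d_g^{n_3+n_4}\,T_k^*h^*\mu_g\to m':=(\ell_3,\ell_4)^*(\nu_3\otimes\nu_4).$$

Here $\ker\ell_3$ and $\ker\ell_4$ are the preimages under $Dh(p)$ of $E^s_g(h(p))$ and $E^u_g(h(p))$.

The measures $d_f^{n_1+n_2}T_k^*\mu_f$ have bounded mass on each ball. So (4.1) shows that $d_f^{n_1+n_2}T_k^*h^*\mu_g\to\rho(p)\,m$. Thus two normalizations of one sequence of measures converge to the nonzero measures $\rho(p)m$ and $m'$. It follows that $m$ and $m'$ are proportional, and in particular they have the same support.

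Assertion (1) now follows from Lemma 4.1, whose hypotheses hold by Proposition 3.2 applied to $f$ and $f^{-1}$. In the situation of (2) we may reparametrize $\psi_3$ and $\psi_4$ linearly so that $\ell_3=\ell_1$ and $\ell_4=\ell_2$. Then $\nu_1\otimes\nu_2$ is proportional to $\nu_3\otimes\nu_4$, and so $\nu_1$ is proportional to $\nu_3$. $\square$

## §5. Maps with the Same Julia Set

In this section $h$ is a biholomorphism of $\mathbf C^2$, and $S$ is as in §4. We pass from stable directions to stable manifolds. The first half of the following proof is the tangency argument of [BLS, Lemma 6.4], used as in [D].

**Lemma 5.1.** *Suppose that $Dh(p)E^s_f(p)=E^s_g(h(p))$ on a subset of $S$ of positive $\mu_f$ measure. Then $G^+_g\circ h=cG^+_f$ for some $c>0$.*

**Proof.** Choose a compact subset $S'$ of this set, of positive measure, such that (C) holds at all points of $S'$ and $h(S')$, and such that the local stable disks of $g$ vary continuously on $h(S')$. By (D) there are $p\in S'$ and points $p_k\neq p$ of $S'$ which tend to $p$ inside $W^s_f(p)$.

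Take holomorphic coordinates $(u,v)$ centered at $p$ in which the local stable disk of $f$ is $\{v=0\}$, and write $p_k=(u_k,0)$. Consider the preimages under $h$ of the local stable disks of $g$ at $h(p)$ and $h(p_k)$. For large $k$ they contain graphs $v=\eta(u)$ and $v=\eta_k(u)$ over a fixed disk, where

$$\eta_k\to\eta\ \text{ uniformly},\qquad\eta(0)=0,\qquad\eta_k(u_k)=\eta_k'(u_k)=0.$$

We claim that $\eta\equiv0$. If not, then for large $k$ we have $\eta(u_k)\ne0$, so $\eta_k\not\equiv\eta$. By (C) the two graphs are then disjoint. Thus $-\log|\eta_k-\eta|$ is a positive harmonic function. The Harnack estimate for its gradient at $u_k$ reads

$$\left|\frac{\eta'(u_k)}{\eta(u_k)}\right|\le C\log\frac1{|\eta(u_k)|}.$$

The left side is comparable to $1/|u_k|$, and the right side is $O(\log(1/|u_k|))$. This contradiction proves the claim.

Let $\psi$ and $\tilde\psi$ be injective parametrizations of $W^s_f(p)$ and $W^s_g(h(p))$ by $\mathbf C$. By the claim, the closed analytic set

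$$\{(t,t')\in\mathbf C^2:h(\psi(t))=\tilde\psi(t')\}$$

has a one-dimensional irreducible component. Its first projection is injective, so the component is the graph of a holomorphic function $\tau$ on a domain $\Omega\subset\mathbf C$. Since the graph is closed, $\tau\to\infty$ at each point of $\partial\Omega$. By Radó's theorem, $1/\tau$ extended by zero is holomorphic near such a point, so the point is isolated in $\mathbf C-\Omega$. Hence $\overline\Omega$ is open, and $\Omega$ is dense.

Since $h(\psi(\Omega))\subset K^+_g$, we obtain $h(\psi(\mathbf C))\subset K^+_g$, and Lemma 1.2 applies. $\square$

**Theorem 5.2.** *Conditions (1)–(6) of the first Theorem of §0 are equivalent.*

**Proof.** Condition (1) implies all the others, since $K$, $J$, $J^*$ and $\mu$ are the same for all nonzero iterates of a map. Each of (2) and (3) implies (4), by taking holomorphically convex hulls. Condition (4) implies (6) by Lemma 1.1, and clearly (5) implies (6).

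Assume (6), so that $\mu_f(S)>0$. We apply Proposition 4.2 and replace $g$ by $g^{-1}$ if necessary. Then, on a subset of $S$ of positive measure, $Dh$ maps $E^s_f$ to $E^s_g$ and $E^u_f$ to $E^u_g$. Lemma 5.1, applied to $f,g$ and to $f^{-1},g^{-1}$, gives

$$G^+_g\circ h=c^+G^+_f,\qquad G^-_g\circ h=c^-G^-_f.$$

We may assume that $f$ and $g$ are in standard form. By (1.1),

$$\log^+\|h(z)\|\le\max(c^+,c^-)\log^+\|z\|+O(1).$$

So $h$ is polynomial, and for the same reason so is $h^{-1}$. The polynomial diffeomorphisms $hfh^{-1}$ and $g$ have proportional forward Green functions, and (B) gives (1). $\square$

**Corollary 5.3.** *The biholomorphisms of $\mathbf C^2$ which preserve $J_f$ are polynomial. They form a group in which the powers of $f$ have finite index.*

**Proof.** By Theorem 5.2 each of them is polynomial and conjugates a nonzero iterate of $f$ to another. It therefore preserves the axis of $f$ in the Bass–Serre tree of the group of polynomial diffeomorphisms. The stabilizer of this axis is virtually cyclic [La, §4]. $\square$

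**Corollary 5.4.** *If $J_f\subset K_g$, then either $f$ and $g$ have a common nonzero iterate, or $\mu_g(K_f)=0$.*

**Proof.** Taking hulls gives $K_f\subset K_g$. If $\mu_g(K_f)>0$, then by Lemma 1.1 the measures $\mu_f$ and $\mu_g$ are not mutually singular, and Theorem 5.2 applies. $\square$

## §6. Critical Points and Local Rigidity

When $h$ is defined only locally, we cannot transport a whole stable manifold. Instead we reconstruct the map from a slice. By (0.1) and its counterpart for $f^{-1}$, the hypothesis of the next theorem says that at least one of the two critical measures of [BS5] is nonzero.

**Theorem 6.1.** *Suppose that $\lambda^+_f>\log d_f$ or $\lambda^-_f<-\log d_f$. Let $h:U\to\mathbf C^2$ be injective and holomorphic, and suppose that $h_*(\mu_f|_U)$ and $\mu_g$ are not mutually singular. Then there are a polynomial diffeomorphism $\sigma$ and nonzero integers $n,m$ with $\sigma f^n\sigma^{-1}=g^m$.*

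**Remark.** Since $\lambda^++\lambda^-=\log|\det Df|$, the hypothesis can fail only if $f$ is volume preserving. In that case, by [BS6], it fails exactly when $J_f$ is connected. We do not treat such maps here, and we do not claim that $h$ itself is polynomial.

Theorem 6.1 is a consequence of the following result, in which only two curves appear.

**Theorem 6.2.** *Suppose that $\lambda^+_f>\log d_f$. Let $\psi$ be an unstable curve of $f$ of order at most $\theta<1$, and let $\tilde\psi$ be an unstable curve of $g$. If $\nu_\psi=\alpha\,\nu_{\tilde\psi}$ for some $\alpha>0$, then there is a polynomial diffeomorphism $\sigma$ with $\sigma\circ\psi=\tilde\psi$.*

**Proof of Theorem 6.1.** Replacing $f$ by $f^{-1}$ if necessary, we have $\lambda^+_f>\log d_f$. So we may take $\theta<1$ in Proposition 4.2. After replacing $g$ by $g^{-1}$ if necessary, that Proposition provides curves $\psi$ and $\tilde\psi$ as in Theorem 6.2. The resulting $\sigma$ maps an entire curve in $K^-_f$ into $K^-_g$. We conclude by applying Lemma 1.2 and (B) to $f^{-1}$ and $g^{-1}$. $\square$

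For the rest of the section we assume the hypotheses of Theorem 6.2. We put $f$ and $g$ in standard form, and we are free to replace them by positive iterates. Objects belonging to $g$ carry a tilde, and we write $A=A_\psi$ and $\tilde A=A_{\tilde\psi}$. We choose $R_0$ so that (1.3) holds for both maps.

The function $A-\alpha\tilde A$ is harmonic on $\mathbf C$ and bounded above by $A=o(|t|)$, so it is constant. It vanishes on $E_\psi=E_{\tilde\psi}$. Thus

$$A=\alpha\tilde A. \tag{6.1}$$

**Lemma 6.3.** *The number $\alpha$ is rational, and $d^a=\tilde d^{\,b}$ for some integers $a,b\ge1$.*

**Proof.** For a loop $\gamma\subset K_f^-\cap U_f^+$ put $\Pi(\gamma)=\frac1{2\pi}\int_\gamma d^cG^+$. By (1.2) and (1.3),

$$d^l\,\Pi(\gamma)\in\mathbf Z\quad\text{whenever}\quad d^l\min_\gamma G^+>R_0, \tag{6.2}$$

since $d^l\Pi(\gamma)$ is then the winding number of $\varphi^+$ along $f^l\gamma$. The same holds for $g$.

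Passing to an iterate, let $q$ be a saddle fixed point of $f$. The critical measure $\mu_c^-$ is nonzero, so $f$ is unstably disconnected [BS6]. Thus some component of $W^u(q)\cap U^+$ is not simply connected, and there is a smooth loop $\gamma\subset W^u(q)\cap U^+$ which bounds a disk in $W^u(q)$ meeting $K^+$. The function $G^+$ is not harmonic on this disk, so $\Pi(\gamma)>0$. By (6.2), $\Pi(\gamma)$ is rational.

Choose a small disk $D\subset\mathbf C$ which meets $E_\psi$ and on which $\psi$ is an embedding. A holomorphic disk on which $G^+$ is not harmonic has a transverse intersection with the stable manifold of every saddle point ([BLS, §9]; see also [DL, Lemma 5.1]). This applies to $\psi(D)$. By the inclination lemma there are loops $\gamma_n\subset D$ with $f^n\psi(\gamma_n)\to\gamma$. The form $d^cG^+$ is closed on $U^+$, so for large $n$ and a fixed $c>0$,

$$\frac1{2\pi}\int_{\gamma_n}d^cA=d^{-n}\,\Pi(\gamma),\qquad\min_{\gamma_n}A\ge c\,d^{-n}.$$

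Let $l(n)$ be the least integer with $\tilde d^{\,l(n)}cd^{-n}>\alpha R_0$. By (6.1), and by (6.2) for $g$ and the loop $\tilde\psi(\gamma_n)$, the number

$$\alpha^{-1}\,\Pi(\gamma)\,\tilde d^{\,l(n)}d^{-n}$$

is a positive integer. So $\alpha$ is rational. These integers are bounded, so two of them coincide, which gives the second assertion. $\square$

Passing to iterates, we assume from now on that $\tilde d=d$. We write $\alpha=M/N$ with $M,N$ positive integers. Let $F=f\times g$ act on $\mathbf C^4$, and put

$$\Gamma_n=(f^n\circ\psi,\ g^n\circ\tilde\psi)(\mathbf C),\qquad n\in\mathbf Z.$$

By the subharmonic Denjoy–Carleman–Ahlfors theorem [Ha, Chapter 8], the sets $\{A>R\}$ are connected, because $A=O(|t|^\theta)$ with $\theta<1$. On $\{d^nA>R_0\max(1,\alpha)\}$ the holomorphic functions $(\varphi^+\circ f^n\circ\psi)^N$ and $(\tilde\varphi^+\circ g^n\circ\tilde\psi)^M$ have the same modulus, by (6.1). So there are constants $c_n\in\mathbf C^*$ such that, on this set,

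$$(\varphi^+\circ f^n\circ\psi)^N=c_n\,(\tilde\varphi^+\circ g^n\circ\tilde\psi)^M,\qquad c_{n+1}=c_n^d. \tag{6.3}$$

We convert (6.3) into an algebraic relation by means of an auxiliary polynomial. This device comes from Mahler's method. For its use with Böttcher coordinates in one variable, see [N]; see also [X].

**Lemma 6.4.** *There is a polynomial $Q(c,z,\tilde z)$ on $\mathbf C\times\mathbf C^4$ such that $Q(c,\cdot)\not\equiv0$ for every $c$, and $Q(c_n,\cdot)$ vanishes on $\Gamma_n$ for every $n\in\mathbf Z$.*

**Proof.** Put $u=x/y$, $w=1/y$ and $s=1/\varphi^+$. By (1.2) and the Riemann extension theorem, $s$ is a holomorphic function of $(u,w)$ near $(0,0)$, with $s=w+O(w^2)$. So $\zeta=(u,s,\tilde u,\tilde s)$ is a system of local coordinates at the origin of $(u,w,\tilde u,\tilde w)$-space.

Put $\beta=\frac12\min(1,1/\alpha)$, and fix an integer $B$ with $\beta B>2(1+1/\alpha)$. For a large integer $D$ put $T=BD$. Let $P(u,w,\tilde u,\tilde w)$ be a polynomial of degree at most $D$ in each variable, with unknown coefficients. Expand $P$ in the coordinates $\zeta$ and keep the terms of total degree less than $T$. Divide the result by $\tilde s^M-cs^N$, as a polynomial in $\tilde s$.

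The remainder has at most $MNT^3$ coefficients, each of which is linear in $P$ and polynomial in $c$. For $D$ large we have $(D+1)^4>MNT^3$. So there is a nonzero $P=P_c$, with coefficients in $\mathbf C[c]$, for which the remainder vanishes. After dividing the coefficients by their greatest common divisor, we have $P_c\not\equiv0$ for every $c$. By construction,

$$P_c=O(\|\zeta\|^T)\quad\text{on }\{\tilde s^M=cs^N\}. \tag{6.4}$$

We set $Q(c,z,\tilde z)=(y\tilde y)^{2D}P_c(x/y,1/y,\tilde x/\tilde y,1/\tilde y)$, which is a polynomial.

As $z\to\infty$ in $K^-_f$, we have $|y|\asymp e^{G^+}$ and $\|f^{-1}(z)\|\asymp e^{G^+/d}$. The first component of $f$ has degree at most $d/2$, so $x=O(e^{G^+/2})$. Thus $u$ and $s$ are $O(e^{-G^+/2})$. The same holds for $g$.

Fix $n$, and consider the entire function $H(t)=Q(c_n,f^n\psi(t),g^n\tilde\psi(t))$. By (6.3) and (6.4), as $A(t)\to\infty$ we have

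$$|H(t)|\le C\exp\Big(\big(2D(1+1/\alpha)-\beta T\big)\,d^nA(t)\Big)\longrightarrow0.$$

On any set where $A$ is bounded, $\psi$ and $\tilde\psi$ are bounded, and so is $H$. Hence $H$ is constant, and the constant is zero. $\square$

**Lemma 6.5.** *There are an irreducible proper algebraic subvariety $Y\subset\mathbf C^4$ containing $\Gamma_0$, and an integer $k\ge1$, such that the degrees of $F^{kn}(Y)$, $n\geq0$, are bounded.*

**Proof.** Define $\Phi(c,z,\tilde z)=(c^d,f(z),g(\tilde z))$ on $\mathbf C^*\times\mathbf C^4$. Let $W$ be the Zariski closure of $\bigcup_{n\in\mathbf Z}\{c_n\}\times\Gamma_n$. The map $\Phi$ is finite and maps this union onto itself. So $\Phi(W)=W$, and $\Phi$ permutes the irreducible components of $W$. The Zariski closure of an entire curve is irreducible, so some component $W_0$ contains $\{c_0\}\times\Gamma_0$. Choose $k$ with $\Phi^k(W_0)=W_0$.

By Lemma 6.4, each fiber $W_0(c)$ is a proper subvariety of $\mathbf C^4$. The nonempty fibers all have the same pure dimension, and by Bézout's theorem their components have bounded degree. The automorphism $F^k$ maps $W_0(c)$ into $W_0(c^{d^k})$, so it takes components of fibers to components of fibers. We let $Y$ be a component of $W_0(c_0)$ containing $\Gamma_0$. $\square$

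**Proof of Theorem 6.2.** Passing to iterates, we may take $k=1$ in Lemma 6.5. By [BS1, Proposition 4.2], for every algebraic curve $C\subset\mathbf C^2$,

$$\deg f^n(C)\to\infty\quad\text{and}\quad\deg g^n(C)\to\infty\qquad(n\to+\infty). \tag{6.5}$$

The closure of the projection of $Y$ to either factor is not a point, and its iterates have bounded degree. By (6.5), both projections are dominant.

Suppose that $\dim Y=3$, so that $Y=\{P=0\}$ with $P$ irreducible. The irreducible polynomials $P\circ F^{-n}$ define the hypersurfaces $F^n(Y)$, so they have bounded degree. Since the second projection is dominant, there is a $\tilde z$ for which $P(\cdot,\tilde z)$ is nonconstant. The polynomials

$$z\mapsto P(f^{-n}(z),\tilde z)=(P\circ F^{-n})(z,g^n(\tilde z))$$

then have bounded degree. This contradicts (6.5) for the curve $\{P(\cdot,\tilde z)=0\}$.

Thus $\dim Y=2$, and the function field of $F^n(Y)$ is a finite extension of $\mathbf C(x,y)$. Let $\Delta_n\subset\mathbf C^2$ be the union of the curves over which this extension ramifies. Then $\Delta_n=f^n(\Delta_0)$. A generic linear form $\ell$ in $\tilde z$ generates the extension, and it satisfies an irreducible equation $R_n(z,\ell)=0$ of total degree at most $\deg F^n(Y)$. The curve $\Delta_n$ lies in the zero set of the product of the leading coefficient and the discriminant of $R_n$ with respect to $\ell$. So its degree is bounded, and (6.5) shows that $\Delta_0=\emptyset$.

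The complement of a finite set in $\mathbf C^2$ is simply connected, so the extension is trivial. In other words, $Y$ is the graph of a rational map $\sigma$, and $F^n(Y)$ is the graph of $\sigma_n=g^n\sigma f^{-n}$. The coordinates of $\sigma_n$ are rational functions of bounded degree. Since $g$ is an automorphism, the curve of poles of $\sigma_n$ is the image under $f^n$ of the curve of poles of $\sigma$. By (6.5) this curve is empty, so $\sigma$ is polynomial.

Interchanging the two factors shows that $\sigma$ has a polynomial inverse. Finally $\sigma\circ\psi=\tilde\psi$, since $\Gamma_0\subset Y$. $\square$

Combining Theorem 6.1 with Lemma 1.1, we obtain a statement about sets alone.

**Corollary 6.6.** *Suppose that $f$ is not volume preserving or that $J_f$ is disconnected. If a biholomorphism between neighborhoods of $K_f$ and $K_g$ maps $K_f$ onto $K_g$, then some nonzero iterates of $f$ and $g$ are polynomially conjugate.*

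## References

[Be] A. F. Beardon, Polynomials with identical Julia sets. Complex Variables Theory Appl. 17, 195–200 (1992).

[BLS] E. Bedford, M. Lyubich and J. Smillie, Polynomial diffeomorphisms of $\mathbf C^2$. IV: The measure of maximal entropy and laminar currents. Invent. Math. 112, 77–125 (1993).

[BS1] E. Bedford and J. Smillie, Polynomial diffeomorphisms of $\mathbf C^2$: Currents, equilibrium measure and hyperbolicity. Invent. Math. 103, 69–99 (1991).

[BS3] E. Bedford and J. Smillie, Polynomial diffeomorphisms of $\mathbf C^2$. III: Ergodicity, exponents and entropy of the equilibrium measure. Math. Ann. 294, 395–420 (1992).

[BS5] E. Bedford and J. Smillie, Polynomial diffeomorphisms of $\mathbf C^2$. V: Critical points and Lyapunov exponents. J. Geom. Anal. 8, 349–383 (1998).

[BS6] E. Bedford and J. Smillie, Polynomial diffeomorphisms of $\mathbf C^2$. VI: Connectivity of $J$. Ann. of Math. 148, 695–735 (1998).

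[BT] E. Bedford and B. A. Taylor, A new capacity for plurisubharmonic functions. Acta Math. 149, 1–40 (1982).

[BV] S. Bera and K. Verma, Rigidity of the escaping set of polynomial automorphisms of $\mathbf C^2$. arXiv:2601.07681.

[CD1] S. Cantat and R. Dujardin, Holomorphically conjugate polynomial automorphisms of $\mathbf C^2$ are polynomially conjugate. Bull. London Math. Soc. 56 (2024).

[CD2] S. Cantat and R. Dujardin, Some rigidity results for polynomial automorphisms of $\mathbf C^2$. Preprint (2024).

[DS] T.-C. Dinh and N. Sibony, Rigidity of Julia sets for Hénon type maps. J. Mod. Dyn. 8, 499–548 (2014).

[D] R. Dujardin, Polynomial automorphisms of $\mathbf C^2$ with the same equilibrium measure. arXiv:2610.37600.

[DF] R. Dujardin and C. Favre, The dynamical Manin–Mumford problem for plane polynomial automorphisms. J. Eur. Math. Soc. 19, 3421–3465 (2017).

[DFG] R. Dujardin, C. Favre and T. Gauthier, When do two rational functions have locally biholomorphic Julia sets? Trans. Amer. Math. Soc. 376 (2023).

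[DL] R. Dujardin and M. Lyubich, Stability and bifurcations for dissipative polynomial automorphisms of $\mathbf C^2$. Invent. Math. 200, 439–511 (2015).

[FS] J. E. Fornæss and N. Sibony, Complex dynamics in higher dimensions. In: Complex Potential Theory (Montreal, 1993), Kluwer, 131–186 (1994).

[FM] S. Friedland and J. Milnor, Dynamical properties of plane polynomial automorphisms. Ergodic Theory Dynam. Systems 9, 67–99 (1989).

[Ha] W. K. Hayman, *Subharmonic Functions*, Vol. 2. Academic Press, 1989.

[Ho] M. Hochman, Geometric rigidity of $\times m$ invariant measures. J. Eur. Math. Soc. 14, 1539–1563 (2012).

[HO] J. H. Hubbard and R. Oberste-Vorth, Hénon mappings in the complex domain I: The global topology of dynamical space. Publ. Math. IHÉS 79, 5–46 (1994).

[JX] Z. Ji and J. Xie, Local rigidity of Julia sets. Preprint (2023).

[La] S. Lamy, L'alternative de Tits pour $\mathrm{Aut}[\mathbf C^2]$. J. Algebra 239, 413–437 (2001).

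[Le] N. Levenberg, Monge–Ampère measures associated to extremal plurisubharmonic functions in $\mathbf C^n$. Trans. Amer. Math. Soc. 289, 333–343 (1985).

[LP] G. Levin and F. Przytycki, When do two rational functions have the same Julia set? Proc. Amer. Math. Soc. 125, 2179–2190 (1997).

[N] K. D. Nguyen, Transcendence of polynomial canonical heights. arXiv:2112.14937.

[PS] C. Pugh and M. Shub, Ergodic attractors. Trans. Amer. Math. Soc. 312, 1–54 (1989).

[X] J. Xie, Algebraicity criteria, invariant subvarieties and transcendence problems from arithmetic dynamics. arXiv:2202.09032.
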